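\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\medskip\noindent\textbf{Remark.}}{\medskip}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\rK}{\mathrm{K}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
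\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\cone}{cone}

\begin{document}
\title{Motivic Serre invariants, wild ramification, and root stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
Let $R$ be a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field $k$. The motivic Serre invariant of Loeser and Sebag \cite{LS} measures the set of $K$-points of a smooth proper $K$-variety. It is the class, modulo $\LL-1$, of the special fiber of a weak N\'eron model. Its Euler characteristic, the rational volume, is the analogue of the number of points of a variety over a finite field.

Nicaise and Sebag proved the corresponding analogue of Grothendieck's trace formula \cite[Theorem 5.4]{NS}. Let $X$ be a generically smooth flat $R$-variety, $Z$ a proper subvariety of its special fiber, and $\varphi$ a generator of the tame Galois group $G(K^t/K)$. Write $X(d)$ for the base change of $X$ to the tame extension of degree $d$. If $X$ has a \emph{tame} resolution, meaning that all multiplicities in its special fiber are invertible in $k$, then
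\begin{equation}\label{old}
\chi_{top}\bigl(S_Z(X(d))\bigr)=\Tr\bigl(\varphi^d\mid H(\,]Z[\,\widehat{\times}_K\widehat{K^t},\Q_\ell)\bigr).
\end{equation}
Here $S_Z$ is the Serre invariant with support in $Z$, and $]Z[$ is the tube of $Z$.

Nicaise extended this formula to special formal schemes \cite{Ni1}, and to cohomologically tame abelian varieties and curves with a tame point (see \cite{Ni2,Ni3}). Hrushovski and Loeser gave a proof without resolution in residue characteristic zero \cite{HL}, and Smeets treated proper varieties with logarithmic good reduction \cite{Sm}. Each of these results contains a tameness condition. Without one, \eqref{old} already fails for the equation $x^p=p$, and the error term is computed in \cite{Ni3}. The failure cannot be repaired within $\ell$-adic cohomology. An elliptic curve and a torsor under it have the same Chow motive with rational coefficients, but their rational volumes can differ \cite[\S7]{Ni2}.

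In this paper we remove the tameness condition by changing the cohomology. Suppose that $k$ has characteristic $p>0$. To every flat $R$-variety $X$ and every subvariety $Z$ of $X_s$ we attach a $\Z/2$-graded $k$-vector space $\HH_Z(X)$ with an action of $G(K^t/K)$. The definition does not refer to a resolution. Our main result, Theorem \ref{trace}, concerns a generically smooth $X$ that admits a resolution adapted to $Z$, \emph{with arbitrary multiplicities}. It states that $\HH_Z(X)$ has finite dimension and that
\begin{equation}\label{new}
\chi_{top}\bigl(S_Z(X(d))\bigr)=\Tr\bigl(\varphi^d\mid \HH_Z(X)\bigr)
\end{equation}
for all $d$ prime to $p$. The trace is a Brauer trace, and the equality holds in $\Z$. The formula is valid in equal and in mixed characteristic, for every $p$ and in every dimension.

If $X$ is proper and $Z=X_s$, then $\HH_Z(X)$ depends only on the generic fiber, and it is functorial for correspondences in algebraic $\rK$-theory. As a consequence, on varieties with a resolution the rational volume is a derived invariant, and it is additive in semi-orthogonal decompositions (Corollary \ref{derived}). For example, a full exceptional collection forces the existence of a rational point.

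The space $\HH_Z(X)$ is the first term of a sequence $\HH^{(p)}_Z(X),\HH^{(p^2)}_Z(X),\ldots$. In the proper case, the traces on the later terms eventually agree with the traces on tame $\ell$-adic cohomology. The whole sequence yields a version in characteristic $p$ of the theorem of Denef and Loeser on truncated arcs \cite{DLo}, which includes contact orders divisible by $p$ (Corollary \ref{arcs}).

The construction goes as follows. The ordinary monodromy cannot distinguish a component of multiplicity $N$ from one of multiplicity $pN$, but the group scheme $\mu_p$ can. After extracting a $p$-th root of a uniformizer, $\mu_p$ fixes the tame components and acts generically freely on the wild ones. We isolate the fixed locus by localizing equivariant $\rK$-theory at a primitive $p$-th root of unity $\zeta$. With rational coefficients, this localization kills the punctured neighborhood of the special fiber. We therefore carry it out integrally, term by term on a weight complex. The result is a module killed by $1-\zeta$, and its length is the Euler characteristic that we want.

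The model for this construction is the Brauer quotient of a permutation module \cite{Br}, together with its geometric form in Smith theory \cite{Tr}. Applying an additive functor to a weight complex is an idea of Gillet and Soul\'e \cite{GS1}, developed by Bondarko \cite{Bo}. Related complexes were attached to degenerations in \cite{BGS}. The six operations on stacks that we use are due to Hoyois \cite{Ho1,Ho2} and to Khan and Ravi \cite{KR}.

We do not remove the hypothesis that a resolution exists. It is satisfied in relative dimension at most two, so that \eqref{new} is unconditional there (Corollary \ref{surfaces}). Resolution in equal characteristic $p$ has recently been announced, for instance in \cite{Ti}; we make no use of this.

The paper is arranged as follows. Section \ref{prel} collects the facts on motives that we need. In Section \ref{models} we construct regular models over root stacks and use them to compute Serre invariants. The cohomology is defined in Section \ref{cohom}, and the trace formula is proved in Section \ref{formula}. Section \ref{app} contains the applications.

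\section{Preliminaries}\label{prel}
\subsection{Notation and conventions}
From now on, $k$ is algebraically closed of characteristic $p>0$, and $t$ is a uniformizer of $R$. The prime-to-$p$ part of an integer $N>0$ is denoted by $N'$. For every $m>0$ we put $R(m)=R[\tau]/(\tau^m-t)$, with fraction field $K(m)$, and $X(m)=X\times_RR(m)$. The fields $K(e)$ with $e$ prime to $p$ exhaust $K^t$, and we write $G_e=G(K(e)/K)=\mu_e(k)$.

Varieties are reduced, separated and of finite type. A \emph{resolution} of a flat $R$-variety $X$ is a proper morphism $h:Y\to X$ which is an isomorphism over $K$, such that $Y$ is regular and flat over $R$, and $Y_s=\sum_{i\in I}N_iE_i$ has strict normal crossings. For $\emptyset\ne J\subset I$ we use the notation
$$E_J=\bigcap_{j\in J}E_j,\qquad E_J^o=E_J\setminus\bigcup_{i\notin J}E_i,\qquad m_J=\gcd\{N_j\mid j\in J\}.$$
Locally along $E_J^o$ we have $t=u\prod_{j\in J}x_j^{N_j}$, with $u$ a unit. The equations $uz^{m'_J}=1$ define a $\mu_{m_J'}$-torsor $\wt E_J^o\to E_J^o$.

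\begin{definition}
The resolution $h$ is \emph{adapted} to a locally closed subvariety $Z\subset X_s$ if $h^{-1}(Z)$ is a union of strata $E_J^o$ for which $E_J$ is proper over $k$. We then put $I_Z=\{i\in I\mid E_i^o\subset h^{-1}(Z)\}$.
\end{definition}

If $X$ is proper, every resolution is adapted to $X_s$. If $Z$ is proper, every resolution of the blow-up of $X$ along $Z$ is adapted to $Z$.

For generically smooth $X$, we write $S_Z(X)\in K_0(Var_k)/(\LL-1)$ for the class of the inverse image of $Z$ in a N\'eron smoothening of the formal completion of $X$ \cite[\S3]{NS}. In mixed characteristic one also identifies universally homeomorphic varieties \cite{CLNS}. This affects neither Euler characteristics nor rational motives.

Let $W=W(k)$ and $\Lambda=W[\zeta]$, where $\zeta$ is a primitive $p$-th root of unity. Then $\Lambda$ is a discrete valuation ring with uniformizer $1-\zeta$ and residue field $k$. We denote its fraction field by $F$ and its normalized valuation by $v$. A subscript $F$ indicates extension of scalars to $F$.

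\emph{Graded} means $\Z/2$-graded. Dimensions, lengths, traces, determinants and classes in Grothendieck groups are taken in the alternating sense. The trace of an automorphism of finite order prime to $p$ on a $k$-vector space is always its Brauer trace, computed from the Teichm\"uller lifts of the eigenvalues. A \emph{homological functor} to graded modules is an additive functor that takes the shift to the change of parity, and exact triangles to exact hexagons. An object is \emph{built from} a finite list of objects if it is an iterated extension of them.

\subsection{$\rK$-theoretic motives}\label{motives}
By a stack we mean a quotient $[T/\Gm]$, with $T$ a separated $R$-scheme of finite type. This includes all separated $R$-schemes of finite type. Representable means representable by schemes.

Let $\cD(\fT)$ be the stable $\infty$-category of modules over the spectrum $\mathrm{KGL}$ in the genuine stable motivic homotopy category of a stack $\fT$ \cite{Ho1,Ho2,KR}, and let $\one$ be its unit. We use the following facts.
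\begin{itemize}
\item Direct images exist for all morphisms. For representable morphisms one has the six operations, with proper and smooth base change, the projection formula, and the localization triangles.
\item The objects of $\cD(\fT)$ are the Bott periodic, homotopy invariant Nisnevich sheaves of modules over algebraic $\rK$-theory, on the smooth representable $\fT$-stacks \cite[\S\S3 and 5]{Ho2}. For a vector bundle $q:V\to\fT$, each of $q_*\one$, $q_!\one$ and $q^!\one$ is isomorphic to $\one$.
\item If $\fT$ is regular, then $\one$ is $\rK$-theory itself, which agrees with the $\mathrm G$-theory of coherent sheaves. In particular, $\rK_0(\fT)=\mathrm{End}(\one)$ acts naturally on all objects of $\cD(\fT)$.
\end{itemize}
Let $\iota:D\to\fT$ be a closed immersion of regular stacks. Quillen's d\'evissage, applied to all smooth $\fT$-stacks, shows that the class $[\cO_D]$ defines an isomorphism
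\begin{equation}\label{purity}
\one\cong\iota^!\one ,
\end{equation}
exactly as for schemes \cite[13.6.3]{CD}.

For $x_1,\ldots,x_s\in\rK_0(\fT)$, we call
$$\Kos(x_1,\ldots,x_s)=\bigotimes_{a=1}^s\cone(x_a:\one\to\one)$$
a \emph{Koszul object of length $s$}. If $\sum_\alpha D_\alpha$ is a sum of regular divisors meeting transversally, we define the strata $D_A$ and $D_A^o$ as above, now allowing $A=\emptyset$.

\begin{lemma}\label{snc}
Let $\fT$ be a regular stack.
\begin{enumerate}
\item Let $j$ be the inclusion of the complement of $\sum_\alpha D_\alpha$, and $\iota_A$ the inclusion of $D_A$. Then $j_*\one$ is built from the objects $\iota_{A*}\one[|A|]$, and $j_!\one$ is built from the objects $\iota_{A*}\one[-|A|]$. The unit is built from the direct images of the units of the $D_A^o$. Moreover,
$$(j_*\one)|_{D_A^o}\cong\Kos\bigl(1-[\cO(-D_\alpha)]\,;\ \alpha\in A\bigr).$$
\item Let $q:P\to\fT$ be a torsor under $\Gm^s$. Then $\rK_0(\fT)\to\rK_0(P)$ is surjective, and $q_*\one$ and $q_!\one$ are shifts of Koszul objects of length $s$.
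\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $j_\alpha$ be the inclusion of the complement of $D_\alpha$. By \eqref{purity} there is a triangle
$$\iota_{\alpha*}\one\to\one\to j_{\alpha*}\one .$$
Its first arrow restricts on $D_\alpha$ to $\iota_\alpha^*[\cO_{D_\alpha}]=1-[\cO(-D_\alpha)]$. Iterating this triangle gives the claim about the unit.

If $\alpha\notin A$, then $[\cO_{D_\alpha}]$ restricts on $D_A$ to $[\cO_{D_\alpha\cap D_A}]$. Hence $j_{\alpha*}\one\otimes N\to j_{\alpha*}j_\alpha^*N$ is invertible for $N=\iota_{A*}\one$. Induction on the number of divisors gives
$$j_*\one\cong\bigotimes_\alpha\cone(\iota_{\alpha*}\one\to\one),$$
which implies both claims about $j_*\one$. Likewise, $j_!\one$ is the tensor product of the fibers of the maps $\one\to\iota_{\alpha*}\one$.

(2) For $s=1$, the stack $P$ is the complement of the zero section in a line bundle. The claims then follow from localization, homotopy invariance and \eqref{purity}. The general case follows by induction, using the surjectivity on $\rK_0$ and the projection formula.
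\end{proof}

For a stack $\fT$ over a field $\kappa\in\{k,K\}$, let $M(\fT)\in\cD(\kappa)$ be the direct image of its unit. Let $\mathrm{Corr}(\kappa)$ be the category of $\rK$-correspondences. Its objects are the smooth proper $\kappa$-varieties, and $\Hom(V_1,V_2)=\rK_0(V_1\times V_2)$. Since $M(V)$ is the sheaf $U\mapsto\rK(U\times V)$, we obtain an additive functor
$$M:\mathrm{Corr}(\kappa)\longrightarrow\mathrm{Ho}\,\cD(\kappa).$$
It is monoidal, its source is rigid, and it is bijective on morphisms out of the unit. Hence it is fully faithful; compare \cite{Ta1}.

\subsection{Extension of additive functors}
The next lemma is a form of the construction of pure functors in \cite{Bo}.

\begin{lemma}\label{extend}
Let $\cC\subset\cD(\fT)$ be a small full additive subcategory such that $\Hom(M,N[a])=0$ for all $M,N\in\cC$ and $a>0$. Let $H$ be an additive functor from $\mathrm{Ho}\,\cC$ to graded modules over a commutative ring $C$. Then $H$ extends canonically to a homological functor on $\cD(\fT)$. If $x\in\mathrm{End}(\one)$ acts on $H$ by a scalar $c\in C$, then it acts by $c$ on the extension.
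\end{lemma}
\begin{proof}
Let $\mathcal P$ be the category of additive presheaves of spectra on $\cC$. It is the stable presentable category freely generated by the additive $\infty$-category $\cC$ \cite[\S C.1.5]{Lu}. Thus $H$ extends uniquely to a colimit-preserving functor $\widehat H$ from $\mathcal P$ to the derived category of graded $C$-modules.

Mapping spectra define an exact functor $y:\cD(\fT)\to\mathcal P$. The hypothesis says that mapping spectra between objects of $\cC$ are connective, so $y|_\cC$ is the Yoneda embedding. The required extension is $\bigoplus_aH_a(\widehat H\circ y)$, graded by total parity.

The element $x$ defines a natural endomorphism of the identity of $\cC$, and hence of the identity of $\mathcal P$, compatibly with $y$. The resulting endomorphism of $\widehat H$ agrees with $c$ on $\cC$. By the universal property, it agrees with $c$ everywhere.
\end{proof}

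\section{Regular models over root stacks}\label{models}
The aim of this section is to resolve the base change of a resolution to a root stack whose order may be divisible by $p$. For $m>0$, put
$$S_m=[\Spec R(m)/\mu_m]=[T_m/\Gm],\qquad T_m=\Spec R[\tau,w^{\pm1}]/(w\tau^m-t),$$
where $\tau$ and $w$ have weights $1$ and $-m$. The stack $S_m$ is regular. Its generic fiber is $\Spec K$, and its reduced special fiber is $B_m=B\mu_{m,k}$. We write $\cL_m$ for the ideal sheaf of $B_m$, and also for the pull-backs of this line bundle. If $m=ne$, there is a natural morphism $S_m\to S_n$, under which $\cL_n$ pulls back to $\cL_m^{e}$.

Fix a resolution $h:Y\to X$.

\begin{prop}\label{toroidal}
For every $m>0$ there is a proper representable morphism $\fY\to Y\times_RS_m$ which is an isomorphism over $K$ and has the following properties.
\begin{enumerate}
\item The stack $\fY$ is regular, and its reduced special fiber is a sum $\sum_\alpha D_\alpha$ of regular divisors meeting transversally.
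\item Each non-empty stratum $D_A^o$ of the special fiber lies over a single stratum $E_J^o$. It is a torsor under $\Gm^{|J|-|A|}$ over the $B_m$-stack
$$\fE_J=[P_J/\mu_m].$$
Here $g=\gcd(m,m_J)$, the scheme $P_J$ is the $\mu_g$-torsor over $E_J^o$ with local equation $uz^g=1$, and $\mu_m$ acts through a surjection onto $\mu_g$.
\item Over each non-empty $E_J^o$ there is a stratum with $|A|=|J|$. If $J=\{i\}$, this is the only stratum over $E_i^o$, and $\tau$ vanishes along it to order $N_i/g$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $T$ be the normalization of $Y\times_RT_m$. Choose an open $U\subset Y$ on which $t=u\prod_{j\in J}x_j^{N_j}$, and put $w_0=w/u$. Then $U\times_RT_m$ is the pull-back, along $(x_j):U\to\mathbb A^J_\Z$, of the toric scheme
$$w_0\tau^m=\prod_{j\in J}x_j^{N_j},\qquad w_0\text{ invertible}.$$
Let $Q_J$ be the saturation of its monoid. The group $Q_J^{gp}$ is free on the $x_j$ and $\tau$, so $\Z^J\to Q_J^{gp}$ is injective with torsion-free cokernel. Therefore $U\times_{\mathbb A^J}\Spec\Z[Q_J]$ is log smooth over the log regular scheme $U$. By \cite[8.2 and 4.1]{Ka} it is log regular and normal, so it equals $T|_U$. No condition on the $N_j$ is needed here.

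The units of $Q_J$ are the powers of
$$z=\tau^{-m/g}\prod_{j\in J}x_j^{N_j/g}.$$
Hence the reduced inverse image of $E_J^o\cap U$ in $T$ is $(E_J^o\cap U)\times\Gm$, with coordinate $z$ of weight $-m/g$, and on it $w=uz^g$. Setting $w=1$, we see that the reduced inverse image of $E_J^o$ in $[T/\Gm]$ is $[P_J/\mu_m]$.

The cone dual to $Q_J$ is the face $\mathbb R_{\ge0}^J$ of $\mathbb R^I_{\ge0}$, taken with respect to the lattice
$$\Bigl\{(a_i)\in\Z^I\ \Big|\ m\text{ divides }\sum_ia_iN_i\Bigr\}.$$
Choose a regular subdivision of $\mathbb R_{\geq 0}^I$. It defines a $\Gm$-equivariant toroidal resolution of $T$ \cite[\S\S9--10]{Ka}, and we let $\fY$ be its quotient by $\Gm$.

The divisors $D_\alpha$ correspond to the rays of the subdivision. A cone spanned by $|A|$ rays, with interior contained in the interior of $\mathbb R^J_{\ge0}$, gives a stratum which is a torsor over $\fE_J$ under a split torus of dimension $|J|-|A|$. This proves (1), (2) and the first part of (3). Finally, the primitive vector on the $i$-th axis has $a_i=m/g$, and the order of $\tau$ there is $a_iN_i/m=N_i/g$.
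\end{proof}

Note that $\fE_J$ is regular, although $P_J$ need not be reduced when $p$ divides $g$. The case where $m$ is prime to $p$ recovers the computation of Serre invariants in \cite[\S4]{NS}.

\begin{cor}\label{serre}
Suppose that $X$ is generically smooth and that $h$ is adapted to $Z$. For every $d$ prime to $p$,
$$S_Z(X(d))=\sum_{i\in I_Z,\ N_i|d}[\wt E_i^o].$$
\end{cor}
\begin{proof}
Take $m=d$. The scheme $\fY\times_{S_d}\Spec R(d)$ is regular, it is proper over $X(d)$, and it has the same generic fiber. Its smooth locus therefore gives a N\'eron smoothening \cite[3.1/2]{BLR}. The special fiber of this locus consists of the strata with $|A|=1$ along which $\tau$ has order one. Those lying over some $E_J^o$ with $|J|>1$ are torsors under non-trivial split tori, so their classes vanish modulo $\LL-1$. The others are the $\wt E_i^o$ with $N_i|d$.
\end{proof}

\section{Cohomology of wild degenerations}\label{cohom}
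\subsection{Pure motives over $B\mu_n$}
Let $n$ be a power of $p$, where for the moment we allow $n=1$. Let $\cC_n\subset\cD(B_n)$ be the full subcategory of the objects $f_*\one$, where $f:E\to B_n$ is proper and representable and $E$ is regular.

\begin{lemma}\label{negative}
If $M,N\in\cC_n$ and $a>0$, then $\Hom(M,N[a])=0$.
\end{lemma}
\begin{proof}
Let $M$ and $N$ come from $f_1:E_1\to B_n$ and $f_2:E_2\to B_n$. Write $E_1=[T/\mu_n]$. Since $\mu_n$ is infinitesimal, every open subscheme of $T$ is stable. Also, every affine $\mu_n$-scheme of finite type embeds equivariantly as a closed subscheme in a representation. Hence $E_1$ has a finite stratification by stacks that are closed in vector bundles over $B_n$.

By localization, we may replace $M$ by $f_!\one$, where $f:E\to B_n$ is one of these strata. Then $P=E\times_{B_n}E_2$ admits a closed immersion $\iota$ into a vector bundle $q:V\to E_2$. Adjunction and base change give
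$$\Hom(f_!\one,f_{2*}\one[a])=\Hom(\iota_*\one,q^!\one[a])=\rK_{-a}(V\text{ on }P).$$
As $V$ is regular, the last group is $\mathrm G_{-a}(P)=0$.
\end{proof}

By Section \ref{motives}, $\mathrm{Ho}\,\cC_1=\mathrm{Corr}(k)$. Fix an additive functor $\theta$ from $\mathrm{Corr}(k)$ to finitely generated graded $W$-modules. Unless stated otherwise, we take topological periodic cyclic homology
$$\theta(V)=TP_0(V)\oplus TP_1(V).$$
It is finitely generated over $W$ by \cite[Theorem B]{BM}. After inverting $p$, it is naturally isomorphic to the even and odd crystalline cohomology of $V$ \cite[Theorem 5.2]{Ta2}. We denote by $\Theta$ the extension of $\theta$ to $\cD(k)$ given by Lemma \ref{extend}.

From now on, $n=p^r$ with $r\ge1$. Let $\pi:B_n\to\Spec k$ be the projection, and put $\xi=[\cL_n]$, so that $\rK_0(B_n)=\Z[\xi]/(\xi^n-1)$. For $N\in\cC_n$, define
$$H(N)=\bigl(\Theta(\pi_*N)\otimes_{W[\xi]}\Lambda\bigr)/(\text{torsion}),\qquad\text{where }\xi\mapsto\zeta .$$
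Thus $H(N)_F$ is the $\zeta$-eigenspace of $\xi$ on $\Theta(\pi_*N)_F$. By Lemmas \ref{extend} and \ref{negative}, $H$ extends to a homological functor
$$\bH:\cD(B_n)\longrightarrow(\text{graded }\Lambda\text{-modules}),$$
on which $\xi$ acts as multiplication by $\zeta$. The displayed formula for $H$ is used only on $\cC_n$. It does not compute $\bH$ on other objects.

\subsection{Definition and formal properties}
Let $f:X\to\Spec R$ be a flat $R$-variety, and $Z$ a locally closed subvariety of $X_s$. Consider the morphisms
$$X_K\xrightarrow{\ j\ }X\times_RS_n\xleftarrow{\ i_Z\ }Z\times_kB_n\xrightarrow{\ f_Z\ }B_n .$$
For $e$ prime to $p$, put
$$\Psi_{Z,e}(X)=f_{Z!}\,i_Z^*\,j_*\,f_K^*M(\Spec K(e))\ \in\ \cD(B_n).$$
The group $G_e$ acts on this object, and the objects form a direct system as $e$ varies.

\begin{definition}
We put
$$\HH^{(n)}_Z(X)=\varinjlim_e\bH\bigl(\Psi_{Z,e}(X)\bigr),\qquad\HH_Z(X)=\HH^{(p)}_Z(X).$$
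\end{definition}

\begin{prop}\label{formal}
\leavevmode
\begin{enumerate}
\item $\HH^{(n)}_Z(X)$ is a graded $k$-vector space with an action of $G(K^t/K)$. Its invariants under $G(K^t/K(e))$ are $\bH(\Psi_{Z,e}(X))$.
\item If $h:Y\to X$ is proper and an isomorphism over $K$, then $\HH^{(n)}_Z(X)=\HH^{(n)}_{h^{-1}(Z)}(Y)$.
\item There is an additive functor $V\mapsto\HH^{(n)}(V)$ from $\mathrm{Corr}(K)$ to graded $k$-linear representations of $G(K^t/K)$, such that $\HH^{(n)}_{X_s}(X)=\HH^{(n)}(X_K)$ whenever $X$ is proper and generically smooth.
\end{enumerate}
\end{prop}
\begin{proof}
The line bundle $\cL_n$ is trivial over $K$, so $\xi$ acts as the identity on $\Psi_{Z,e}(X)$. It also acts as $\zeta$ on $\bH$. Hence $1-\zeta$ kills $\bH(\Psi_{Z,e}(X))$.

For $q:\Spec K(ce)\to\Spec K(e)$, we have $q_*q^*=c$ and $q^*q_*=\sum_\sigma\sigma$ in $\mathrm{Corr}(K)$, where $\sigma$ runs through $G(K(ce)/K(e))$. Since $c$ is invertible in $k$, this proves (1).

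Points (2) and (3) follow from proper base change. For (3), put
$$\HH^{(n)}(V)=\varinjlim_e\bH\bigl(i^*j_*M(V\times_KK(e))\bigr),$$
where $i$ and $j$ are now the inclusions of $B_n$ and $\Spec K$ in $S_n$.
\end{proof}

\section{A trace formula without tameness}\label{formula}
The purpose of this section is to compute the character of $\HH^{(n)}_Z(X)$ on a resolution. We start with a variant of the classical vanishing of Koszul Euler characteristics \cite{Se}.

\begin{lemma}\label{koszul}
Let $\fT$ be a regular stack, and $\Phi$ a homological functor from $\cD(\fT)$ to graded $\Lambda$-modules. Suppose that $\Phi(\one)$ is finitely generated and that $\Phi(\Kos(x_1,\ldots,x_s))$ is torsion. Then the alternating length of the latter module is $v(\det(x_1\mid\Phi(\one)_F))$ if $s=1$, and it is zero if $s\ge2$.
\end{lemma}
\begin{proof}
Put $V_a=\Phi(\Kos(x_1,\ldots,x_a))$. These modules are finitely generated, and $x_s$ acts on them compatibly with the exact hexagons relating them. Since $V_s$ is torsion, $x_s$ is invertible on $(V_{s-1})_F$, and the alternating length of $V_s$ is $v(\det(x_s\mid(V_{s-1})_F))$.

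If $s\ge2$, the hexagon for $x_{s-1}:V_{s-2}\to V_{s-2}$ shows that $(V_{s-1})_F$ has class zero in the Grothendieck group of finite-dimensional $F[x_s]$-modules. So $x_s$ has the same characteristic polynomial on its even and odd parts, and the alternating determinant is $1$.
\end{proof}

Fix a resolution $h:Y\to X$ adapted to $Z$. Let $e_0$ be the least common multiple of the $N_i'$, and let $e$ be a multiple of $e_0$ that is prime to $p$. We apply Proposition \ref{toroidal} with $m=ne$. For a stack $\fT$ over $S_m$, put
$$\wt\fT=\fT\times_{S_e}\Spec R(e).$$
This is a $G_e$-torsor over $\fT$. Since $\mu_m=\mu_n\times\mu_e$, the morphism $\wt S_m=[\Spec R(m)/\mu_n]\to S_n$ is finite, and it identifies $\wt B_m$ with $B_n$.

If $\fT$ is representable over $B_m$, we thus get a representable morphism $f:\wt\fT\to B_n$. For $N\in\cD(\fT)$, we put
$$\bH_c(\fT,N)=\bH\bigl(f_!(N|_{\wt\fT})\bigr).$$
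This is a homological functor from $\cD(\fT)$ to graded $\Lambda[G_e]$-modules.

\begin{lemma}\label{finite}
Suppose that $E_J$ is non-empty and proper.
\begin{enumerate}
\item The module $\Theta M(\wt E_J^o)$ is finitely generated. For $\theta=TP$, every element of $G_e$ has the same trace on $\Theta M(\wt E_J^o)_F$ as on $H_c(\wt E_J^o,\Q_\ell)$.
\item The module $\Theta M(\wt\fE_J)$ is finitely generated. The $\zeta$-eigenspace of $\xi$ on $\Theta M(\wt\fE_J)_F$ is zero if $n$ divides $m_J$. Otherwise it is $G_e$-equivariantly isomorphic to $\Theta M(\wt E_J^o)_F$.
\item The module $\bH_c(\fE_J,\one)$ is finitely generated, and $G_e$ acts on it through $G_{e_0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply Proposition \ref{toroidal} with $e$ in place of $m$. Take the closure of a stratum over $E_J^o$ with $|A|=|J|$, and pull it back to $\Spec R(e)$. This gives a smooth equivariant compactification of $\wt E_J^o$, whose boundary is a sum of smooth $G_e$-stable divisors meeting transversally.

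By Lemma \ref{snc}, $M(\wt E_J^o)$ is built equivariantly from the motives of the closed strata, each shifted by its codimension. This proves finite generation. It also shows that both traces are the alternating sum of the traces on the closed strata. These strata are smooth and proper, so their crystalline and $\ell$-adic Lefschetz numbers both equal the intersection number of the graph with the diagonal.

(2) The stack $\wt\fE_J=[P_J/\mu_n]$ is a $\mu_c$-gerbe over $\wt E_J^o$, where $c=n/\gcd(n,m_J)$. The group $\mu_c$ acts on $\cL_n$ by a faithful character. Decomposing coherent sheaves by weight, after taking the product with any smooth $k$-scheme, gives
$$M(\wt\fE_J)=\bigoplus_{a=0}^{c-1}\xi^a\,M(\wt E_J^o).$$
The element $\xi^c$ is the class of a line bundle on the scheme $\wt E_J^o$, so it is unipotent. It also has finite order, so it acts trivially on any $F$-vector space. Hence
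$$\Theta M(\wt\fE_J)_F\cong\Theta M(\wt E_J^o)_F\otimes_F F[\xi]/(\xi^c-1).$$
This proves (2), because $\zeta^c=1$ exactly when $n\nmid m_J$.

(3) Write $\fE_J=D_A^o$ with $|A|=|J|$. For $C\supset A$, the stack $\wt D_C$ is regular and proper over $B_n$, so it defines an object of $\cC_n$. By Lemma \ref{snc}(1), it suffices to show that $H$ is finitely generated on these objects. For this it is enough that $\Theta M(\wt D_C)$ be finitely generated. By both parts of Lemma \ref{snc}, $M(\wt D_C)$ is built from shifts of objects $M(\wt\fE_L)$ with $L\supset J$. So (2) applies.

Finally, $G_e$ acts on $P_J$ through its quotient of order $m_J'$, which divides $e_0$. Hence it acts on the $B_n$-stack $\wt\fE_J$ through $G_{e_0}$.
\end{proof}

\begin{prop}\label{character}
For every choice of $\theta$, the space $\HH^{(n)}_Z(X)$ has finite dimension and equals $\bH(\Psi_{Z,e}(X))$. As virtual characters of $G_e$,
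$$[\HH^{(n)}_Z(X)]=\sum_{i\in I_Z,\ n\nmid N_i}[\Theta M(\wt E_i^o)_F].$$
\end{prop}
\begin{proof}
The morphism $\wt\fY\to X\times_RS_n$ is proper and representable, with generic fiber $X\times_RK(e)\to X_K$. Let $j$ now denote the inclusion of $X_K$ in $\fY$, and let $\mathfrak Z$ be the reduced inverse image of $Z$ in $\fY$. Proper base change, together with smooth base change along $\wt\fY\to\fY$, gives an equivariant isomorphism
$$\bH(\Psi_{Z,e}(X))\cong\bH_c\bigl(\mathfrak Z,(j_*\one)|_{\mathfrak Z}\bigr).$$
Since $h$ is adapted to $Z$, the stack $\mathfrak Z$ is a union of strata $D_A^o$. By localization, it suffices to study the modules
$$Q_A=\bH_c\bigl(D_A^o,(j_*\one)|_{D_A^o}\bigr),\qquad D_A^o\subset\mathfrak Z .$$
They are killed by $1-\zeta$, because $\xi$ acts as the identity on $j_*\one$.

Let $D_A^o$ lie over $E_J^o$. By Lemma \ref{snc}, the restriction of $j_*\one$ to $D_A^o$ is the pull-back of a Koszul object of length $|A|$ on $\fE_J$. Pushing forward along the torsor $D_A^o\to\fE_J$ adds $|J|-|A|$ further factors. Thus, up to a change of parity,
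\begin{equation}\label{piece}
Q_A\cong\bH_c\bigl(\fE_J,\Kos(x_1,\ldots,x_{|J|})\bigr)
\end{equation}
for suitable $x_a\in\rK_0(\fE_J)$.

By Lemma \ref{finite}(3), $Q_A$ is finitely generated, so it has finite dimension over $k$. Since $e$ is invertible in $\Lambda$, the same lemma shows that $G_e$ acts on $Q_A$ through $G_{e_0}$. Both properties pass to $\bH(\Psi_{Z,e}(X))$. They hold for every choice of $e$, so Proposition \ref{formal}(1) gives the first assertion.

Fix a character $\psi:G_e\to W^*$, and denote isotypic parts by a superscript $\psi$. If $|J|\ge2$, then $\dim Q_A^\psi=0$ by \eqref{piece} and Lemma \ref{koszul}.

Suppose that $J=\{i\}$. Then $D_A^o=\fE_i$. Write $D=D_A$ and $\eta=[\cO(-D)]\in\rK_0(D)$. By Lemmas \ref{snc} and \ref{koszul},
\begin{equation}\label{det}
\dim Q_A^\psi=v\Bigl(\det\bigl(1-\eta\mid\bH_c(\fE_i,\one)^\psi_F\bigr)\Bigr).
\end{equation}
Now apply Lemma \ref{snc}(1) to the boundary of $\fE_i$ in $D$. The extension by zero and the direct image of $\one$ are built from the same closed strata, with shifts of the same parity. These closed strata give objects of $\cC_n$, on which $\bH_F$ is the $\zeta$-eigenspace of $(\Theta\pi_*)_F$. Hence
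\begin{equation}\label{class}
[\bH_c(\fE_i,\one)_F]=[\Theta M(\wt\fE_i)_F^{\,\xi=\zeta}]
\end{equation}
in the Grothendieck group of finite-dimensional $F[G_e][\eta]$-modules.

If $n$ divides $N_i$, the class \eqref{class} is zero by Lemma \ref{finite}(2). So \eqref{det} vanishes.

If $n$ does not divide $N_i$, then $N_i$ divides $m$. By Proposition \ref{toroidal}(3), $\eta=[\cL_m]$ on $\fE_i$. On $\wt\fE_i$ we have $\eta^e=\xi$ and $\eta^n=[\cL_e]=1$. Thus $\eta=\xi^b$ there, where $be\equiv1\pmod n$. It follows that $1-\eta$ acts on $\bH_c(\fE_i,\one)$ by the scalar $1-\zeta^b$, which is a uniformizer of $\Lambda$. Therefore \eqref{det} equals $\dim\bH_c(\fE_i,\one)_F^\psi$. By \eqref{class} and Lemma \ref{finite}(2), this is $\dim\Theta M(\wt E_i^o)_F^\psi$.

Adding the contributions of all strata completes the proof.
\end{proof}

\begin{theorem}[Trace formula]\label{trace}
Let $X$ be a flat $R$-variety and $Z$ a locally closed subvariety of $X_s$. Let $h:Y\to X$ be a resolution adapted to $Z$, with $Y_s=\sum_{i\in I}N_iE_i$ and no condition on the $N_i$. For every $n=p^r$ with $r\geq1$, the space $\HH^{(n)}_Z(X)$ has finite dimension, and for every $d>0$,
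\begin{equation}\label{general}
\Tr\bigl(\varphi^d\mid\HH^{(n)}_Z(X)\bigr)=\sum_{i\in I_Z,\ n\nmid N_i,\ N_i'|d}N_i'\,\chi_{top}(E_i^o).
\end{equation}
If $X$ is generically smooth and $d$ is prime to $p$, then
$$\chi_{top}\bigl(S_Z(X(d))\bigr)=\Tr\bigl(\varphi^d\mid\HH_Z(X)\bigr)=\sum_{i\in I_Z,\ N_i|d}N_i\,\chi_{top}(E_i^o).$$
\end{theorem}
\begin{proof}
The automorphism $\varphi$ acts on $\wt E_i^o$ as a generator of the covering group $\mu_{N_i'}(k)$. If $N_i'\nmid d$, then $\varphi^d$ has no fixed points and has order prime to $p$. Its trace on $H_c(\wt E_i^o,\Q_\ell)$ is then zero \cite[Theorem 3.2]{DLu}. Averaging over the covering group gives $\chi_{top}(\wt E_i^o)=N_i'\chi_{top}(E_i^o)$, and this is the trace when $N_i'|d$.

Formula \eqref{general} now follows from Proposition \ref{character} and Lemma \ref{finite}(1). For $n=p$ and $d$ prime to $p$, the conditions in the sum say that $N_i$ divides $d$. We conclude by Corollary \ref{serre}.
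\end{proof}

\begin{cor}\label{surfaces}
Let $X$ be any generically smooth flat $R$-variety with $\dim X_K\le2$, and $Z$ any proper subvariety of $X_s$. Then $\HH_Z(X)$ has finite dimension, and \eqref{new} holds for all $d$ prime to $p$.
\end{cor}
\begin{proof}
Blow up $Z$, resolve the singularities by \cite{CP}, and give the special fiber strict normal crossings by \cite{CJS}. The result is a resolution adapted to $Z$.
\end{proof}

\begin{remark}
Suppose that $X$ is smooth and proper over $R$. Then $e_0=1$, and $\Psi_{X_s,1}(X)$ is the cone of $1-\xi$ on the object of $\cC_n$ defined by $X_s\times B_n$. Hence
$$\HH(X_K)=\bigl(TP(X_s)/(\text{torsion})\bigr)\otimes_Wk$$
is the reduction of a lattice in the crystalline cohomology of $X_s$.

Suppose instead that $X_K=\Spec L$, with $L/K$ separable of degree divisible by $p$. The normalization of $X(e)$ then maps to $S_p$. So, for $n=p$, the object $\Psi_{X_s,e}(X)$ is built from shifts of the direct image of $\one$ under $\Spec k\to B_p$. On this object $\xi=1$, so $H$ vanishes on it. Therefore $\HH(\Spec L)=0$, whereas the tame $\ell$-adic cohomology is non-zero. This accounts for the example $x^p=p$.
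\end{remark}

\section{Applications to rational points and truncated arcs}\label{app}
\subsection{Comparison to $\ell$-adic cohomology}
We call a smooth proper $K$-variety $V$ \emph{resolvable} if some proper flat model of $V$ admits a resolution. This is automatic if $\dim V\le2$.

\begin{cor}
If $V$ is resolvable and $n$ is a sufficiently large power of $p$, then for all $d>0$,
$$\Tr\bigl(\varphi^d\mid\HH^{(n)}(V)\bigr)=\Tr\bigl(\varphi^d\mid H(V\times_KK^t,\Q_\ell)\bigr).$$
\end{cor}
\begin{proof}
If $n$ exceeds all $N_i$, the right-hand side of \eqref{general} is $\sum_{N_i'|d}N_i'\chi_{top}(E_i^o)$. This is the $\ell$-adic trace, by Nicaise's A'Campo formula \cite[\S2]{Ni3}.
\end{proof}

Thus the error term in \eqref{old} for $V$ is the difference between the traces on $\HH^{(n)}(V)$, for large $n$, and on $\HH^{(p)}(V)$.

\subsection{Derived categories and rational points}
Over $\Q$, the existence of a rational point is not a derived invariant \cite{AAFH}, and it does not follow from the existence of a full \'etale-exceptional collection \cite{BDLM}. Over $K$, the trace formula shows that the derived category does determine the rational volume. For a resolution of a proper model of $V$, and for any $N>0$, put
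$$a_N(V)=\sum_{N_i=N}\chi_{top}(E_i^o).$$

\begin{cor}\label{derived}
The integers $a_N(V)$ do not depend on the model or the resolution. Moreover, the following hold for resolvable smooth projective $K$-varieties.
\begin{enumerate}
\item If $V_1\cong V_2$ in $\mathrm{Corr}(K)\otimes\mathbb F_p$, then $a_N(V_1)=a_N(V_2)$ for all $N$. In particular, $V_1$ and $V_2$ have the same rational volume over every finite tame extension of $K$. This applies if $D^b(V_1)$ and $D^b(V_2)$ are equivalent as $K$-linear triangulated categories.
\item If there is a $K$-linear semi-orthogonal decomposition
$$D^b(V)=\langle D^b(V_1),\ldots,D^b(V_s)\rangle,$$
then $a_N(V)=\sum_ba_N(V_b)$ for all $N$.
\item If in (2) each $V_b$ is the spectrum of a finite separable extension $L_b$ of $K$, then $\chi_{top}(S(V))$ is the number of $b$ with $L_b=K$. In particular, a non-empty $V$ with a full exceptional collection has a $K$-point.
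\end{enumerate}
\end{cor}
\begin{proof}
Put $\HH^{(1)}=0$. For $r\ge0$ and $d$ prime to $p$, formula \eqref{general} gives
$$\Tr\bigl(\varphi^d\mid\HH^{(p^{r+1})}(V)\bigr)-\Tr\bigl(\varphi^d\mid\HH^{(p^r)}(V)\bigr)=\sum_{c|d}c\,a_{p^rc}(V).$$
By M\"obius inversion, each $a_N(V)$ is a fixed linear combination of traces on the spaces $\HH^{(n)}(V)$. These spaces are additive functors on $\mathrm{Corr}(K)$ that are killed by $p$, by Proposition \ref{formal}. This proves the independence of the resolution and the first part of (1).

Equivalences, and the embeddings and projections of a semi-orthogonal decomposition, are given by kernels \cite{Or,Ku}. They therefore induce isomorphisms and direct sum decompositions in $\mathrm{Corr}(K)$. This proves the rest of (1), and (2). Point (3) is the case $N=1$ of (2), because $a_1(V)=\chi_{top}(S(V))$ vanishes when $V(K)$ is empty.
\end{proof}

Varying $\theta$ gives more than Euler characteristics. Let $Mot_k$ be the category of numerical motives over $k$ with rational coefficients. By \cite{GS2}, the Serre invariant has an image in $K_0(Mot_k)/(\LL-1)$.

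\begin{cor}
In the situation of Corollary \ref{derived}(1), let $d$ be prime to $p$ and sufficiently divisible. Then $S(V_1\times_KK(d))$ and $S(V_2\times_KK(d))$ have the same image in $K_0(Mot_k)/(\LL-1)$.
\end{cor}
\begin{proof}
Denote the two images by $s_1$ and $s_2$. By Corollary \ref{serre}, each has the form $\sum_{p\nmid N_i}[\wt E_i^o]$. Since $Mot_k$ is semi-simple \cite{Ja}, the pairing
$$\langle M,N\rangle=\sum_{a\in\Z}\dim\Hom(M,N(a))$$
on $K_0(Mot_k)/(\LL-1)$ is positive definite.

For a smooth proper $k$-variety $U$, let $\theta$ be the quotient of $\rK_0(U\times-)$ by numerical equivalence, tensored with $W$. It is finitely generated, and by Riemann--Roch its rank is $\langle[U],-\rangle$. Proposition \ref{character}, together with the compactifications in Lemma \ref{finite}(1), gives $\dim\HH(V_b)=\langle[U],s_b\rangle$ for this choice of $\theta$. So $s_1-s_2$ is orthogonal to every $[U]$. It is also an integral combination of such classes, and hence it is zero.
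\end{proof}

\subsection{Truncated arcs in characteristic $p$}
Let $X$ be a smooth connected $k$-variety, $f:X\to\Spec k[t]$ a dominant morphism, and $x$ a closed point of $f^{-1}(0)$. Let $\mathcal X_{d,1,x}$ be the scheme of $d$-jets $\gamma$ on $X$ such that $\gamma(0)=x$ and $f(\gamma(s))\equiv s^d\bmod s^{d+1}$.

\begin{cor}\label{arcs}
Suppose that $f^{-1}(0)$ has an embedded resolution $h:Y\to X$ which is an isomorphism outside $f^{-1}(0)$, and for which $h^{-1}(x)$ is a divisor. Then for every $d=p^rd'>0$,
$$\chi_{top}(\mathcal X_{d,1,x})=\Tr\bigl(\varphi^d\mid\HH^{(p^{r+1})}_x(X\times_{k[t]}k[[t]])\bigr).$$
\end{cor}
\begin{proof}
We compute the left-hand side as in \cite[\S2]{DLo}. The change of variables formula for $h$ holds in every characteristic \cite{CLNS}. It expresses $[\mathcal X_{d,1,x}]$ as a sum indexed by the strata $E_J^o\subset h^{-1}(x)$ and the solutions of $\sum_{j\in J}k_jN_j=d$ in positive integers. Up to a power of $\LL$, each term is the class of the locus
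$$u\prod_{j\in J}y_j^{N_j}=1$$
in the product over $E_J^o$ of the punctured normal bundles of the $E_j$.

If $|J|>1$, a non-trivial torus acts freely on this locus, so its Euler characteristic is zero. If $J=\{i\}$, the locus is universally homeomorphic to $\wt E_i^o$. Hence
$$\chi_{top}(\mathcal X_{d,1,x})=\sum_{i\in I_x,\ N_i|d}N_i'\,\chi_{top}(E_i^o).$$
Now $N_i$ divides $d$ if and only if $p^{r+1}\nmid N_i$ and $N_i'|d$. So this sum is \eqref{general} for $n=p^{r+1}$.
\end{proof}

\end{document}
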